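\documentclass[11pt,letterpaper]{article}
\usepackage{times,fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proofof}[1]{\begin{proof}[Proof of #1]}{\end{proof}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}

\title{GSP with Independent Values Beats the $1-1/e$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the welfare of the Generalized Second Price auction (GSP) when advertisers have independent private values, nobody overbids, and ties are broken at random. We prove that the Bayesian Price of Anarchy is at most $1.44$, for any number of slots, any click-through rates and any distributions. Every equilibrium therefore attains more than $69\%$ of the optimal welfare. The bound of Caragiannis et al.\ gives $34\%$, and no guarantee above $79.5\%$ is possible.

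Independence is necessary for this result: with correlated values the welfare can fall to a $1-1/e\approx 63\%$ fraction of the optimum. Our proof exploits independence by comparing each advertiser with a fictitious outsider who bids optimally against the whole market. The exact Price of Anarchy, which lies between $1.259$ and $1.44$, remains open.
\end{abstract}

\section{Introduction}

Search engines have long sold the advertising slots on a results page through the Generalized Second Price auction (GSP). Each advertiser names a price per click. The slots are filled from the top in order of these bids, and a click costs an advertiser the bid just below his own. The rule is simple, but it is not truthful, and at equilibrium an advertiser may be ranked below a competitor who values clicks less. How much welfare can be lost in this way?

For pure equilibria with full information the answer is known quite precisely. The worst ratio of optimal to equilibrium welfare, called the Price of Anarchy, lies between $1.259$ and $1.282$ \cite{LPL10,CK15}. Advertisers are, however, uncertain about their competitors. In the standard model of this uncertainty the values are drawn independently and the advertisers play a Bayes-Nash equilibrium (BNE). A sequence of papers lowered the upper bound for this model from $8$ to $2.927$, and the worst known example is still the one with full information. This leaves open whether uncertainty can cost GSP most of its welfare, or whether the auction is about as efficient with uncertainty as without it.

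\paragraph{Results}
We show that the Bayesian Price of Anarchy of GSP with independent values is at most $1.44$ (Theorem~\ref{thm.main}). The worst-case efficiency of GSP thus lies between $69.4\%$ and $79.5\%$. The distributions may be asymmetric and may have atoms, and strategies may be randomized. In particular, the theorem covers mixed Nash equilibria of the full information game.

The bound is smaller than $e/(e-1)\approx1.582$, and an example shows that correlated values can push the ratio up to that number (Proposition~\ref{prop.corr}). So Theorem~\ref{thm.main} cannot be proved by any argument that tolerates correlation, including the semi-smoothness method behind the bound of $2.927$.

The proof adds an imaginary bidder, the \emph{outsider}, who faces all the equilibrium bids. His optimal bidding rule tells us how to divide the lost welfare among the real bidders. By independence, the market he faces is the market of any real bidder $i$, plus one more bid drawn from $i$'s own distribution. His optimality conditions can therefore be combined with those of each real bidder separately. We deduce that each bidder's share of the loss is at most $0.44$ times the welfare that this same bidder receives.

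We assume that ties are broken uniformly at random. Any other rule based on the bids is also covered, provided that ties at positive bids have probability zero at the equilibrium. The theorem does not address no-regret outcomes, irrational bidders or uncertain quality factors, all of which are allowed in \cite{CK15}.

\paragraph{Related work}
The model is that of Edelman et al.\ \cite{EOS07} and Varian \cite{Var07}, who show that efficient equilibria exist under full information. Gomes and Sweeney \cite{GS14} show that this can fail in the Bayesian setting, even with identical distributions.

Paes Leme and Tardos \cite{PLT10} bound the Bayesian Price of Anarchy by $8$. Lucier and Paes Leme \cite{LPL10}, whose paper is our starting point, improve this to $3.164$ and give the lower bound of $1.259$. Caragiannis et al.\ \cite{CK15} prove $2.927$ for BNE with arbitrarily correlated values, $2.310$ for mixed and coarse correlated equilibria, and $1.282$ for pure equilibria. Ding et al.\ \cite{DWQL13} show that $1.259$ is exact for pure equilibria with four slots. Kroll et al.\ \cite{KST26} use smoothness to obtain tight bounds for coarse correlated equilibria of auctions with budgets, including GSP, under the weaker requirement that bidders do not overbid in expectation. They record $1.259$ as the best known lower bound for the requirement used here.

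The closest results in spirit concern the single-item first-price auction. Its efficiency is exactly $1-1/e$ with correlated values \cite{ST13,Syr14}. Hoy et al.\ \cite{HTW18} used independence to raise this to $0.743$, and Jin and Lu \cite{JL23} found the exact value $1-1/e^2$. See \cite{Short26} for a shorter proof and \cite{HSV26} for first-price auctions with many units. Our outsider resembles the pseudo bidder of Jin and Lu, who also competes against the full bid distribution, and his bidding rule comes from ironing in the sense of Myerson \cite{Mye81}. The first-price analyses do not apply to GSP, where a bid sets a neighbor's price and overtaking a rival can be harmful.

\section{Preliminaries}

There are $n$ bidders and $n$ slots, with click-through rates $\alpha_1\ge\dots\ge\alpha_n\ge\alpha_{n+1}=0$. Bidder $i$ has value $v_i\geq0$ per click and bids $b_i\geq0$. Let $b_{(k)}$ be the $k$th highest bid, with $b_{(n+1)}=0$. GSP ranks the bidders by bid, ordering tied bidders uniformly at random. The bidder of rank $k$ receives $\alpha_k$ clicks and pays $b_{(k+1)}$ for each. If $\sigma(i)$ is the rank of bidder $i$, the social welfare is $SW=\sum_i\alpha_{\sigma(i)}v_i$. Its maximum over all rankings is $OPT$. Fixed and known quality factors can be absorbed into the values and bids.

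\subsection{Bayesian setting}

The values are independent and have finite means. Each bidder chooses a bid using his own value and private randomness, so the pairs $(v_i,b_i)$ are independent. Let $x_i(b)$ and $p_i(b)$ be the expected clicks and the expected total payment of bidder $i$ when he bids $b$. Call a pair $(v,b)$ \emph{optimal} for $i$ if $b\le v$ and $b$ maximizes $vx_i-p_i$ over $[0,v]$. A \emph{BNE} is a strategy profile in which every $(v_i,b_i)$ is almost surely optimal. As in \cite{PLT10,LPL10,CK15}, we exclude overbidding, which is a dominated strategy. The \emph{Bayesian Price of Anarchy} is the supremum of $\E[OPT]/\E[SW]$ over all instances and all BNE.

We may assume that the equilibrium is \emph{monotone}, meaning that $v_i$ and $b_i$ are nondecreasing functions of one uniform random quantile. To see this, recouple the laws of $v_i$ and $b_i$ in that way. This preserves $b_i\le v_i$, all the functions $x_j,p_j$, and all expected payments. Since $x_i$ is nondecreasing, it cannot decrease $\E[v_ix_i(b_i)]$. It cannot increase $i$'s expected utility either, because the old strategy was optimal. So the new profile is a BNE with the same welfare.

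\subsection{Click and payment measures}

Let $S$ be a multiset of at most $n$ bids. Someone who bids just above $y\geq0$ against $S$ has clicks, price per click and total payment
\[
X_S(y)=\alpha_{1+|\{s\in S:\,s>y\}|},\qquad
L_S(y)=\max\big(\{0\}\cup\{s\in S:s\le y\}\big),\qquad P_S=X_SL_S .
\]
Put $X_S(0-)=\alpha_{1+|S|}$ and $L_S(0-)=P_S(0-)=0$. The functions $X_S$ and $P_S$ are nondecreasing and right-continuous, so they define measures $dX_S$ and $dP_S$ on $[0,\infty)$. These satisfy
\begin{equation}\label{eq.W}
dP_S=y\,dX_S+dW_S ,
\end{equation}
where $dW_S$ has an atom of size $X_S(y-)\,(y-L_S(y-))\geq0$ at each $y\in S$. We call $dW_S$ the \emph{surcharge}. It is the rise in the cost of the clicks that one already had before passing $y$.

When a bidder $i$ is fixed we drop the index $i$. We take expectations of these objects in three markets:
\begin{itemize}
\item $X,P,W$ refer to the bids of $i$'s opponents;
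\item $X^b,P^b,W^b$ refer to those bids together with one fixed bid $b$;
\item $X^*,P^*,W^*$ refer to all $n$ equilibrium bids.
\end{itemize}
By independence, $X^*=\E[X^{b_i}]$ and $P^*=\E[P^{b_i}]$ for every $i$. The definitions give
\begin{align}
&X^b(y)=X(y),\quad P(y)\le P^b(y)\le yX(y)\quad\text{for }y\ge b,\qquad P^b(b)=bX(b),\label{eq.above}\\
&dX^b=dX,\quad dP^b\le dP\quad\text{on }(b,\infty),\label{eq.meas}\\
&X^b(b-)\le X(b-)\le x(b)\le X(b),\qquad P^b(b-)\le p(b)\le b\,x(b).\label{eq.own}
\end{align}
If $(v,b)$ is optimal, its utility $u=vx(b)-p(b)$ satisfies
\begin{equation}\label{eq.opt}
u\ge vX(y)-P(y)\quad(0\le y<v),\qquad u\ge vX(y-)-P(y-)\quad(0\le y\le v).
\end{equation}
These follow by letting a deviating bid tend to $y$ from above or below. The case $0-$ follows by bidding $0$.

\section{Bayesian Price of Anarchy}

\begin{theorem}\label{thm.main}
With independent values, every BNE of GSP satisfies $\E[OPT]\le1.44\,\E[SW]$.
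\end{theorem}

Fix a monotone BNE and let $\theta=0.44$. The proof consists of three lemmas. The first describes the outsider. Informally, $\tau(y)$ is the least value at which he would choose to pass the bid level $y$.

\begin{lemma}\label{lem.outsider}
There is a nondecreasing function $\tau:[0,\infty)\to[0,\infty]$ with $\tau(y)\ge y$ such that, for $Z=\{y:\tau(y)<\infty\}$:
\begin{enumerate}
\item[(a)] $dX^*$ vanishes outside $Z$, and $\int_Z\tau\,dX^*<\infty$;
\item[(b)] $\int_Z m\,(\tau\,dX^*-dP^*)\ge0$ for every bounded Borel function $m$ that is nondecreasing on each level set of $\tau$.
\end{enumerate}
\end{lemma}

To each bid level $y$ we attach the threshold value
\[
T(y)=y+\theta\,\tau(y).
\]
A bidder will be charged for being above level $y$ with a value less than $T(y)$, and for being below it with a value greater than $T(y)$. For bidder $i$ and bid $b$, write $dX^b=\nu_b^-+\nu_b^+$, where
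\begin{itemize}
\item $\nu_b^-$ is the restriction of $dX^b$ to $[0,b)$, plus an atom of size $x(b)-X^b(b-)$ at $b$;
\item $\nu_b^+$ is the restriction of $dX^b$ to $(b,\infty)$, plus an atom of size $X(b)-x(b)$ at $b$.
\end{itemize}
These represent the clicks that he wins and the clicks that he forgoes. His \emph{charge} is
\[
\Lambda_i(v,b)=\int(T-v)^+\,d\nu_b^-+\int(v-T)^+\,d\nu_b^+ .
\]

\begin{lemma}\label{lem.charge}
$\E[OPT]-\E[SW]\le\sum_i\E[\Lambda_i(v_i,b_i)]$.
\end{lemma}

\begin{lemma}\label{lem.bidder}
Every bidder $i$ satisfies $\E[\Lambda_i(v_i,b_i)]\le\theta\,\E[v_ix_i(b_i)]$.
\end{lemma}

Since $\E[SW]=\sum_i\E[v_ix_i(b_i)]$, Lemmas~\ref{lem.charge} and~\ref{lem.bidder} give Theorem~\ref{thm.main}.

\begin{proofof}{Lemma~\ref{lem.outsider}}
A \emph{cut} is an initial segment of $[0,\infty)$, possibly empty. An outsider with value $t\geq0$ who passes the bids in a cut $C$ has utility $U_t(C)=\int_C(t\,dX^*-dP^*)$. By \eqref{eq.W}, intersecting $C$ with $[0,t]$ does not decrease $U_t$. Also $U_t$ is continuous along monotone sequences of cuts. Hence $U_t$ has a maximizer contained in $[0,t]$, and there is a largest such maximizer $C_t$.

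Let $t<t'$. If $C_{t'}$ were strictly smaller than $C_t$, then extending it to $C_t$ would not decrease $U_t$, and so would not decrease $U_{t'}$, contrary to the choice of $C_{t'}$. Thus $C_t\subseteq C_{t'}$. By continuity, both $\bigcap_{t'>t}C_{t'}$ and $\bigcup_{t'<t}C_{t'}$ maximize $U_t$, and the first of these must equal $C_t$. Define $\tau(y)=\inf\{t:y\in C_t\}$. Then $\tau$ is nondecreasing, $\tau(y)\geq y$, and both $\{\tau\le t\}=C_t$ and $\{\tau<t\}$ maximize $U_t$.

Comparing $C_t$ with $[0,\infty)$ gives $t\,dX^*(\{\tau>t\})\le P^*(\infty)<\infty$, so $dX^*$ vanishes outside $Z$. For $A=\{t<\tau\le t'\}$, the optimality of $C_t$ and $C_{t'}$ gives
\[
t\,dX^*(A)\le dP^*(A)\le t'\,dX^*(A).
\]
Subdividing $(t,t']$ yields $\int_A\tau\,dX^*=dP^*(A)$. The same equality holds on $C_0=\{0\}$. This proves (a). It also shows that every bounded Borel function of $\tau$ has integral zero against the signed measure $\rho^*=\tau\,dX^*-dP^*$ on $Z$.

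Only countably many level sets of $\tau$ contain more than one point. Outside them $y=\sup C_{\tau(y)}$, so there $m$ is a Borel function of $\tau$ and contributes nothing to the integral in (b). A level set $I=\{\tau=t\}$ has $\rho^*(I)=0$. Each final segment $J$ of $I$ has $\rho^*(J)=U_t(C_t)-U_t(C_t\setminus J)\ge0$. On $I$, the function $m$ is a constant plus a nonnegative mixture of indicators of final segments. So $\int_I m\,d\rho^*\ge0$, which proves (b).
\end{proofof}

\begin{proofof}{Lemma~\ref{lem.charge}}
Fix the values, the bids and the ranking. For any real $t$, the $k$ highest values sum to at most $kt+\sum_i(v_i-t)^+$. They therefore exceed the values in the top $k$ slots by at most
\[
\sum_{i:\,\sigma(i)\le k}(t-v_i)^++\sum_{i:\,\sigma(i)>k}(v_i-t)^+ .
\]
Take $t=T(b_{(k)})$, multiply by $\alpha_k-\alpha_{k+1}$ and sum over $k$. The result is an upper bound on $OPT-SW$.

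If $S$ is the multiset of all bids, then $dX_S$ is the sum over $k$ of masses $\alpha_k-\alpha_{k+1}$ placed at $b_{(k)}$. By Lemma~\ref{lem.outsider}(a), the thresholds that have positive weight are almost surely finite. For bidder $i$, the masses with $k\ge\sigma(i)$ lie in $[0,b_i]$ and add up to $\alpha_{\sigma(i)}$. The other masses lie in $[b_i,\infty)$. By independence, the expectations of these two parts given $(v_i,b_i)$ are $\nu^-_{b_i}$ and $\nu^+_{b_i}$. So the terms of bidder $i$ have expectation $\E[\Lambda_i(v_i,b_i)]$.
\end{proofof}

\subsection{Comparing a bidder with the outsider}\label{sec.compare}

We now fix bidder $i$. The next lemma expresses that he does not wish to lower his bid. It is the only place where we use the uniformity of the tie-breaking.

\begin{lemma}\label{lem.down}
If $(v,b)$ is optimal and $J\subseteq[0,b]$ is an interval containing $b$, then $dP(J)\le(2v-b)\,dX(J)$.
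\end{lemma}

\begin{proof}
Write $x=x(b)$, $p=p(b)$ and $\omega=p-P(b-)-b\,(x-X(b-))$. This is the expected surcharge that the bidder pays at level $b$. He pays it exactly when he is ranked above a tied opponent. Given that there is a tie, this has probability at least $1/2$. So $dW(\{b\})\le2\omega$, and \eqref{eq.W} gives
\[
P(b)-p=b\,(X(b)-x)+dW(\{b\})-\omega\le b\,(X(b)-x)+\omega .
\]
Let $X_0=X(b)-dX(J)$ and $P_0=P(b)-dP(J)$. By \eqref{eq.opt} we have $p-P_0\le v(x-X_0)$, and also $\omega\le(v-b)(x-X(b-))\le(v-b)(x-X_0)$. Adding these inequalities,
\[
dP(J)\le b\,(X(b)-x)+(2v-b)(x-X_0)\le(2v-b)\,dX(J).\qedhere
\]
\end{proof}

If ties at positive bids have probability zero, then $dW(\{b_i\})=0$ almost surely, and this proof works for any tie-breaking rule.

\begin{proofof}{Lemma~\ref{lem.bidder}}
\emph{Step 1: one value for each bid.}
Let $G$ be the distribution function of $b_i$, and let $\xi$ be uniform on $(0,1)$ and independent of the bids. By monotonicity, $(v_i,b_i)$ has the same law as $(v_\xi(b_i),b_i)$, where $v_\xi(b)$ is the value at quantile $G(b-)+\xi\,(G(b)-G(b-))$. Fixing $\xi$ changes no bid distribution, and it suffices to prove the inequality for almost every $\xi$. We may therefore assume that the value is a nondecreasing function $v(b)$ of the bid.

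Let $\rho^b=\tau\,dX^b-dP^b=(\tau-y)\,dX^b-dW^b$, restricted to $Z$. By Lemma~\ref{lem.outsider}(a), there is a set $B$ of bids, of probability one, such that for each $b\in B$ the pair $(v(b),b)$ is optimal, $dX^b$ vanishes outside $Z$, and $\rho^b$ is finite. Below, $\E_b$ and $\prob_b$ refer to $b\sim G$.

\medskip\noindent
\emph{Step 2: the multiplier.}
Let $c=8/9$ and read $0/0$ as $0$. For $y\in Z$ define
\begin{align*}
D&=\{y\in Z:\ \tau(y)>2v(b')-b'\text{ for some }b'\in B\text{ with }b'\ge y\},\\
M_b(y)&=\frac{y}{\tau(y)}\,\one\{\tau(y)<c\,v(b)\},\\
m(y)&=\E_b[\,M_b(y)\mid b<y\,]-\one_D(y).
\end{align*}
The conditional expectation is taken to be $0$ if $\prob_b[b<y]=0$, and $M_b=m=0$ outside $Z$. Roughly, $D$ is where the bidder is more aggressive than the outsider, and the first term of $m$ is positive where he is less aggressive.

On a level set of $\tau$, the quantity $M_b(y)$ is nondecreasing in both $y$ and $b$, while $\one_D$ is nonincreasing. Thus $m$ is nondecreasing there, and Lemma~\ref{lem.outsider}(b) gives
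\begin{equation}\label{eq.mult}
\E_b\int m\,d\rho^b\ge0 .
\end{equation}
If $y\in D$, then $\tau(y)>v(b')$ for some $b'\ge y$, and so $M_b(y)=0$ for all $b\le y$. Hence for $b\in B$ and $y\in[0,b]\cap Z$ there are two possibilities:
\begin{equation}\label{eq.cases}
\begin{aligned}
&y\in D\ \text{ and }\ m(y)=-1;\qquad\text{or}\\
&y\notin D,\quad \tau(y)\le2v(b)-b\ \text{ and }\ 0\le m(y)\le M_b(y).
\end{aligned}
\end{equation}
Moreover, $b\in D$ implies $\tau(b)>v(b)$.

\medskip\noindent
\emph{Step 3: the set $D$ above the bid.}
We claim that
\begin{equation}\label{eq.D}
\rho^b\big(D\cap(b,\infty)\big)\ge0\qquad\text{for every }b\in B.
\end{equation}
The set $D\cap(b,\infty)$ is the union of the intervals $I=\{y\in(b,b']:t<\tau(y)<\infty\}$, over $b'\in B$ and rational $t\ge2v(b')-b'$. For each $t$ these intervals are nested, so countably many suffice. Let $J$ be a nonempty final segment of such an $I$, and extend it to an interval $J'$ whose largest point is $b'$. The added points lie outside $Z$, where $dX=dX^b$ vanishes. By \eqref{eq.meas} and Lemma~\ref{lem.down},
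\[
\rho^b(J)\ge t\,dX(J')-dP(J')\ge0 .
\]
A finite union of intervals is a disjoint union of final segments of those intervals: order them by where they start, and remove from each one its predecessors. So every finite union of our intervals has nonnegative measure, and \eqref{eq.D} follows in the limit.

\medskip\noindent
\emph{Step 4: the first term of $m$ above the bid.}
Fix the opponents' bids $S$ and a point $y\in S\cap Z$. For $b<y$, the atom of $\tau\,dX_{S\cup\{b\}}-dP_{S\cup\{b\}}$ at $y$ is
\[
R(b)=(\tau(y)-y)\,dX_S(\{y\})-X_S(y-)\,\big(y-\max\{L_S(y-),b\}\big).
\]
Both $R(b)$ and $M_b(y)$ are nondecreasing in $b$. Chebyshev's association inequality gives
\[
\E_b[M_b(y)\mid b<y]\cdot\E_b[R(b)\one\{b<y\}]\le\E_b[M_b(y)R(b)\one\{b<y\}].
\]
Sum over the distinct points $y$, average over $S$, and use \eqref{eq.D}. We obtain
\[
\E_b\int_{(b,\infty)}m\,d\rho^b\le\E_b\int_{(b,\infty)}M_b\,d\rho^b .
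\]
Together with \eqref{eq.mult}, this shows that the correction term
\[
K(b)=\int_{[0,b]}m\,d\rho^b+\int_{(b,\infty)}M_b\,d\rho^b
\]
satisfies $\E_b[K(b)]\ge0$. Taking expectations in Lemma~\ref{lem.type} below completes the proof.
\end{proofof}

\subsection{The inequality for a single bid}

\begin{lemma}\label{lem.type}
In the setting of Section~\ref{sec.compare}, every $b\in B$ satisfies
\[
\Lambda(v(b),b)+\theta K(b)\le\theta\,v(b)\,x(b).
\]
\end{lemma}

We first isolate the calculus that determines the constant. For $0\le y<1$ and $t\ge y$, let
\[
H(y,t)=\frac{(1-y-\theta t)^++\theta y\,(1-y/t)\,\one\{t<c\}}{1-y}.
\]
For $0\le f<1$, let
\[
g(f)=\begin{cases}
1-2f & f<1/8,\\[2pt]
1-\theta\,(2\sqrt f-f)/(1-f) & 1/8\le f\le4/9,\\[2pt]
\big(1-\theta c/(1-f)\big)^+ & f>4/9,
\end{cases}
\qquad\text{and}\qquad
\Gamma(b)=\int_b^1\frac{g(f)}{1-f}\,df .
\]
The function $g$ is nonnegative and vanishes for $f\ge1-\theta c$.

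\begin{lemma}\label{lem.calc}
\begin{enumerate}
\item[(a)] If $0\le f\le y<1$ and $t\ge y$, then $H(y,t)-\theta\,(f/t)\,\one\{t<c\}\le g(f)$.
\item[(b)] If $0\le b<1$, then $\Phi(b):=b\,(\theta+g(b))+\Gamma(b)\le\theta$.
\end{enumerate}
\end{lemma}

\begin{proofof}{Lemma~\ref{lem.type}}
Write $v,x,p,M,\nu^\pm$ for the quantities that belong to $b$. Let $u=vx-p$ and $\gamma=bx-p\ge0$, so that $u=(v-b)x+\gamma$. Since $m(b)\le M(b)$, we have $\Lambda+\theta K\le A^-+A^+$, where
\begin{align*}
A^-&=\int\big[(T-v)^++\theta m\,(\tau-y)\big]\,d\nu^--\theta\int_{[0,b]}m\,dW^b,\\
A^+&=\int\big[(v-T)^++\theta M\,(\tau-y)\big]\,d\nu^+-\theta\int_{(b,\infty)}M\,dW^b .
\end{align*}
We will define $\kappa\in[0,\theta]$ and prove
\begin{equation}\label{eq.goal}
A^-\le\theta p+\kappa\gamma,\qquad A^++\kappa\gamma\le\theta u .
\end{equation}
These add up to the lemma, since $p+u=vx$.

\medskip\noindent
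\emph{Below the bid.}
Whenever $\tau(y)<cv$, we have
\begin{equation}\label{eq.point}
(T-v)^++\theta M\,(\tau-y)\le\theta y .
\end{equation}
This is clear if $T\le v$. Otherwise put $r=y/\tau\le1$. Using $v\ge\tau$, the right side minus the left side is at least $\tau(1-r)(1-\theta-\theta r)\ge0$.

It follows that the bracket in $A^-$ is at most $\theta y$ throughout $[0,b]\cap Z$. Indeed, by \eqref{eq.cases} there are three cases. If $m=-1$, use $T-v\le\theta\tau$, which holds because $y\le v$. If $m>0$, then $M\geq m>0$ and \eqref{eq.point} applies. If $m=0$, then $\tau\le2v-y$, and so $T-v\le\theta y-(1-2\theta)(v-y)\le\theta y$. Since also $m\ge-1$, equation \eqref{eq.W} shows that $[0,b)$ contributes at most $\theta P^b(b-)$ to $A^-$.

At the point $b$ we keep a sharper estimate. Define
\[
\kappa=\begin{cases}
(T(b)-v)^+/b+\theta\,(1-b/\tau(b)) & \text{if }b>0\text{ and }\tau(b)<cv,\\
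\theta&\text{otherwise.}
\end{cases}
\]
By \eqref{eq.point}, $0\le\kappa\le\theta$. In the first case $b\notin D$, so $0\le m(b)\le M(b)$. In either case, then, the point $b$ contributes at most
\[
\kappa\,\big(b\,\nu^-(\{b\})+dW^b(\{b\})\big)=\kappa\,\big(bx-P^b(b-)\big),
\]
where the equality follows from \eqref{eq.W} and \eqref{eq.above}. Thus $A^-\le(\theta-\kappa)P^b(b-)+\kappa bx$. By \eqref{eq.own}, this is at most $\theta p+\kappa\gamma$.

\medskip\noindent
\emph{Above the bid.}
The bracket in $A^+$ vanishes for $y\ge v$. For $b\le y<v$, \eqref{eq.above} and \eqref{eq.opt} give
\begin{equation}\label{eq.up}
(v-y)X(y)\le vX(y)-P^b(y)\le u .
\end{equation}
If $u=0$ or $b=v$, then $\nu^+$ has no mass below $v$. In that case $A^+\le0$, and \eqref{eq.goal} follows from $\gamma\le u$. Otherwise, rescale money and clicks so that $v=u=1$. Then $b<1$ and $\gamma=bx-p\le b(x-p)=b$.

For $b\le y<1$ let
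\[
s(y)=\int_{[b,y]}(1-z)\,d\nu^+(z),\qquad w(y)=dW^b\big((b,y]\big).
\]
Then $X(y)-P^b(y)=(1-b)x+s(y)-w(y)$, so \eqref{eq.up} gives
\begin{equation}\label{eq.sw}
s(y)\le\gamma+w(y).
\end{equation}
In words, any gain from moving up, beyond the first $\gamma$, must be offset by a surcharge. The surcharge in turn cannot accumulate quickly. By \eqref{eq.above}, integration by parts and \eqref{eq.up},
\begin{equation}\label{eq.wy}
w(y)\le yX(y)-bX(b)-\int_{(b,y]}z\,dX(z)=\int_b^yX(z)\,dz\le\ln\frac{1-b}{1-y}.
\end{equation}

For $0<\lambda<s(1-)$, let $y_\lambda$ be the least $y$ with $s(y)\ge\lambda$, and let $t_\lambda=\tau(y_\lambda)$. The first integral in $A^+$ equals $\int_0^{s(1-)}H(y_\lambda,t_\lambda)\,d\lambda$. For $\gamma<\lambda<s(1-)$, let $y'_\lambda$ be the least $y$ with $w(y)\ge\lambda-\gamma$. By \eqref{eq.sw} and \eqref{eq.wy},
\[
f_\lambda:=1-(1-b)e^{-(\lambda-\gamma)}\le y'_\lambda\le y_\lambda .
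\]
As $\tau$ is nondecreasing, $M(y'_\lambda)\ge(f_\lambda/t_\lambda)\one\{t_\lambda<c\}$. Also, $\int_{(b,\infty)}M\,dW^b$ is at least the integral of $M(y'_\lambda)$ over these $\lambda$. Apply Lemma~\ref{lem.calc}(a) to each $\lambda>\gamma$ and substitute $d\lambda=df_\lambda/(1-f_\lambda)$. This yields
\begin{equation}\label{eq.Aplus}
A^++\kappa\gamma\le\gamma\,(\bar H+\kappa)+\Gamma(b)\le b\,(\bar H+\kappa)+\Gamma(b),
\qquad \bar H=\sup_{b\le y<1}H(y,\tau(y)).
\end{equation}
It remains to bound the right side by $\theta$. For $b=0$ this is Lemma~\ref{lem.calc}(b). For $b>0$ there are three cases.

\emph{Case (i): $\tau(b)\ge c$.} Then $\kappa=\theta$, and Lemma~\ref{lem.calc}(a) with $f=b$ gives $\bar H\le g(b)$. So \eqref{eq.Aplus} is at most $\Phi(b)\le\theta$.

\emph{Case (ii): $\tau(b)<c$ and $T(b)\le1$.} Then $\kappa=\theta-\theta b/\tau(b)$, and Lemma~\ref{lem.calc}(a) gives $\bar H\le g(b)+\theta b/\tau(b)$. Again \eqref{eq.Aplus} is at most $\Phi(b)\le\theta$.

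\emph{Case (iii): $\tau(b)<c$ and $T(b)>1$.} Then $1-\theta c<b<c$, so $\Gamma(b)=0$. Let $z=(c-b)/(1-b)$. For $y\ge b$ we have $T(y)>1$, and hence $H(y,\tau(y))\le\theta(c-y)^+/(1-y)\le\theta z$. Also $b\kappa\le b+\theta c-1+\theta(1-b)z$. By the AM--GM inequality,
\[
b\,(\bar H+\kappa)\le\theta z+\theta c-(1-b)
=\theta+\theta c-\Big(\frac{\theta}{9(1-b)}+(1-b)\Big)
\le\theta+\theta c-\tfrac23\sqrt\theta .
\]
This is less than $\theta$, because $\theta c<0.4<\tfrac23\sqrt\theta$.
\end{proofof}

\begin{proofof}{Lemma~\ref{lem.calc}}
(a) If $t=0$, both sides equal $1$. If $t\ge c$, the left side is at most $(1-\theta c/(1-f))^+$. This is at most $g(f)$, because $2\sqrt f-f\le c$ for $f\le4/9$, and $g\geq3/4>1-\theta c$ on $[0,1/8)$.

Now let $0<t<c$ and $Q=y^2+f(1-y)$. The left side is the larger of
\[
\theta\,\frac{y-Q/t}{1-y}\qquad\text{and}\qquad1-\theta\,\frac{t+Q/t-y}{1-y}.
\]
Since $(y-2/3)^2\ge0$, we have $y(c-y)\le\frac49(1-y)$. So the first expression is at most $(\theta/c)(4/9-f)$. This is nonpositive for $f\ge4/9$. For smaller $f$ it is at most $0.22$, while $g(f)\ge g(4/9)=0.296$.

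For the second expression, use $t+Q/t\geq2\sqrt Q$ and put $z=y/(1-y)\ge f/(1-f)$. The expression is then at most $1-\theta\psi(z)$, where
\[
\psi(z)=2\sqrt{z^2+fz+f}-z .
\]
If $f<1/8$, the Cauchy--Schwarz inequality gives $\psi(z)\ge\sqrt{3f}\ge\sqrt{24}\,f$, and $\theta\sqrt{24}>2$. If $f\ge1/8$, note that $\psi$ is convex and that its derivative at $f/(1-f)$ is $\sqrt f\,(3-f)-1\ge0$. So $\psi(z)\ge\psi(f/(1-f))=(2\sqrt f-f)/(1-f)$. As $2\sqrt f-f\ge c$ for $f\ge4/9$, part (a) follows.

\medskip\noindent
(b) For $b\ge1-\theta c$ we have $\Phi(b)=\theta b\le\theta$. The function $\Phi$ is continuous on $[1/8,1)$. On an interval where $g(b)=1-\theta h(b)/(1-b)$, differentiation gives $\Phi'(b)=\theta-b\,(1+\theta h'(b))/(1-b)$.

On $[4/9,1-\theta c]$ this is $\theta-b/(1-b)<0$. Integrating from the right endpoint,
\[
\Phi(4/9)=\tfrac49(1+\theta)+\ln\tfrac59-(1-\theta c)-\ln(\theta c)<0.3821 .
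\]
On $[1/8,4/9]$ we have $\Phi'(b)=(\theta-\theta\sqrt b-b)/(1-b)$, which has the antiderivative
\[
N(b)=2\theta\big(\sqrt b-\ln(1+\sqrt b)\big)+b+\ln(1-b).
\]
Since $N(4/9)>-0.0063$, we get $\Phi<N+0.3884$ on this interval. The maximum of $N$ is at $\sqrt b=(\sqrt{\theta^2+4\theta}-\theta)/2=0.47885\ldots$, where $N<0.0460$. So $\Phi<0.4344<\theta$ on $[1/8,1-\theta c]$.

Finally, $N(1/8)<0.0362$ and $g(1/8)>0.707$, so $\Gamma(1/8)=\Phi(1/8)-(\theta+g(1/8))/8<0.282$. For $b<1/8$, it follows that
\[
\Phi(b)\le b\,(\theta+1-2b)+(1/8-b)+0.282\le0.407+\theta^2/8<\theta .\qedhere
\]
\end{proofof}

This completes the proof of Theorem~\ref{thm.main}.

\subsection{Correlated values}

The theorem is false without independence. The example below adapts the first-price example of Syrgkanis \cite{Syr14}. A few bidders are spread over a fine grid of bids, so that anyone who moves up pays almost his own bid.

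\begin{proposition}\label{prop.corr}
With correlated values, GSP has Bayes-Nash equilibria without overbidding in which $\E[SW]/\E[OPT]$ is arbitrarily close to $1-1/e$.
\end{proposition}

\begin{proof}
Fix levels $0<z_0<\dots<z_d<1$ and an integer $r\ge2$, and let $k$ be large. There are $k$ slots with one click each, and the other slots have none. There are $k$ \emph{strong} bidders of value $1$. For each $j\ge1$, exactly $r$ of them bid $z_j$, and the rest bid $z_0$.

There are also $k+1$ \emph{weak} bidders, who bid their values. These values depend on a random state in $\{-1,0,\dots,d\}$. In state $-1$ they are all $0$. In state $0$, one is $z_0$ and the others are $0$. In state $j\ge1$ they are all $z_j$. The probability $F_j$ that the state is at most $j$ is defined by
\[
F_{-1}=F_0(1-z_0)=a,\qquad F_j(1-z_j)+\frac{s_j}{r+1/2}=a,\qquad s_j=F_{j-1}(z_j-z_{j-1})\quad(j\geq1).
\]
The $F_j$ increase with $j$, since $F_{j-1}(1-z_j)\le a-s_j$. They are proportional to $a$, and we choose $a$ so that $F_d=1$.

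A weak bidder always faces at least $k$ bids as high as his value, so he cannot get positive utility. A strong bidder has the following options.
\begin{itemize}
\item A bid below $z_0$ earns at most $F_{-1}=a$.
\item A bid off the grid, with $z_j$ the highest level below it, earns $F_j(1-z_j)\le a$.
\item Suppose he bids $z_j$ with $j\ge1$, as one of $\ell$ strong bidders at that level. As $k\to\infty$, his utility tends to $F_j(1-z_j)+s_j/\ell$. This is greater than $a$ at his assigned level, where $\ell=r$. It is less than $a$ at any other such level, where $\ell=r+1$.
\item A bid of $z_0$, as one of $\ell$ strong bidders, earns $a+az_0/(\ell(\ell+1))$. This exceeds $a$, and it tends to $a$ as $k\to\infty$.
\end{itemize}
So the profile is an equilibrium for large $k$.

We have $OPT=k$, and $\E[SW]/k$ tends to $F_0+\sum_{j\ge1}(F_j-F_{j-1})z_j$. As $r\to\infty$, $F_j$ tends to $(1-z_d)/(1-z_j)$. Take $z_d=1-1/e$, and let $z_0$ and the mesh of the grid tend to $0$. The ratio tends to
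\[
\frac1e+\int_0^{1-1/e}\frac{z\,dz}{e(1-z)^2}=1-\frac1e .\qedhere
\]
\end{proof}

\section{Towards a Tight Bayesian PoA}

Fixed values are a special case of independent values, so the three-slot example of Lucier and Paes Leme \cite{LPL10} applies to our model. Together with Theorem~\ref{thm.main}, it gives
\[
1.259\ \le\ \text{Bayesian Price of Anarchy of GSP}\ \le\ 1.44 .
\]
We have not closed this gap, and we do not expect $1.44$ to be tight. Lemma~\ref{lem.type} allows for a bidder who faces a continuum of closely spaced bids. In such a market his rivals would pay nearly their own bids, and we would expect their values to be well above those bids. Because we bound each bidder's charge separately, that extra welfare goes unused.

We conjecture that the three-slot example is the worst case, so that independent uncertainty does not raise the Price of Anarchy of GSP at all. It would also be useful to extend Lemma~\ref{lem.down}, or to find a substitute for it, when ties occur with positive probability and are broken by a fixed priority order.

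\end{document}
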